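\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Black hole dominance in 4d $\cN=4$ Super-Yang-Mills}
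\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The superconformal index of $\cN=4$ $SU(N)$ Super-Yang-Mills is known to contain a
contribution that matches the BPS black holes in AdS$_5$. That this contribution controls the
index at large $N$ and fixed fugacities has so far been an assumption. We prove it in an open,
$N$-independent domain of all four fugacities, corresponding to sufficiently large black holes.
There we determine the full index up to a relative error exponentially small in $N$, including
the one-loop factor for unequal angular chemical potentials. We then obtain the asymptotics of
its Fourier coefficients in an open set of charges of order $N^2$: they equal
$N^{-3}e^{S_\text{BH}}$ times an explicit oscillating factor. The argument starts from the
defining integral and requires no classification of saddle points or Bethe Ansatz solutions.
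\end{abstract}

\tableofcontents

\section{Introduction and results}
\label{sec: intro}

Holography \cite{Maldacena} turns the entropy of a black hole in AdS space into a counting
problem in a conformal field theory. For the 1/16 BPS black holes in AdS$_5\times S^5$
\cite{GR,KLR} that problem is completely explicit, because the superconformal index $\cI_N$ of
$\cN=4$ $SU(N)$ Super-Yang-Mills \cite{Romelsberger,KMMR} is an integral over gauge holonomies.
The question is whether this integral and its Fourier coefficients grow with $N$ as gravity
predicts. In terms of the chemical potentials, the prediction \cite{HHZ,CCMM} is
\be
\label{Theta}
\log\cI_N \simeq -\pi i N^2\,\Theta \;,\qquad
\Theta = \frac{\Delta_1\Delta_2\Delta_3}{\tau\sigma} \;,\qquad
\Delta_1+\Delta_2+\Delta_3 = \tau+\sigma-1 \;.
\ee

Benini and Milan \cite{BM} wrote the index at $\tau=\sigma$ as a sum over solutions to Bethe
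Ansatz (BA) equations, and showed that one ``basic'' solution contributes (\ref{Theta}). Their
formula for the large $N$ limit of the whole index rests on the assumption that the solutions
they did not evaluate are negligible. The black hole contribution is by now understood in
detail. It has been found for $\tau\neq\sigma$ \cite{BCSZZ,Colombo} and as a saddle point
\cite{CBM,CJKL}. At $\tau=\sigma$ its non-perturbative corrections have been matched with
wrapped D3-branes \cite{ABMM}, and Mamroud \cite{Mamroud} evaluated it to all orders in $1/N$.

The assumption has remained, and it is not innocuous. The BA equations have continuous families
of solutions \cite{AHL}, which contribute to the index \cite{GHLP2,BR} and have not been
classified (see \cite{FK} for a recent account). For $\tau\neq\sigma$ the BA formula contains
terms larger than the black hole term \cite{AMNW}. In some regimes there are exponentially large
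black hole saddles that cannot contribute at all \cite{KMWZ}. The full integral is under control
in the Cardy-like limit $\tau,\sigma\to0$ at fixed $N$
\cite{CKKN,Honda,Ardehali,GHLP1,CK,AM,AH}, but those estimates are not uniform in $N$. To our
knowledge, (\ref{Theta}) has not been established for the index itself at any fixed value of the
fugacities in the black hole phase.

In this paper we establish it in an open domain that does not depend on $N$. The domain is
defined in Section~\ref{sec: domain}: essentially, $\tau$ and $\sigma$ are small but finite,
$\im(\tau\sigma)>0$, and the ratio $\sigma/\tau$ may be complex. Our main result is that there,
for every $N\geq1$,
\be
\label{main}
\cI_N = N\,\cA\; e^{-\pi i N^2\Theta}\,\bigl(1+\epsilon_N\bigr) \;,\qquad\qquad
|\epsilon_N| \leq \zeta^{\vartheta N} \;.
\ee
With the notation $\e(x)=e^{2\pi i x}$, the $N$-independent prefactor is
\be
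\label{def A}
\cA = \frac1\kappa\,\sqrt{\frac{i}{\tau\sigma}}\;
e^{-\frac{\pi i}{12}\left(\frac\sigma\tau+\frac\tau\sigma\right)}\,G_\tau\,G_\sigma \;,\qquad
G_\tau = \prod_{m=1}^\infty \frac{1-\e(-m/\tau)}{\prod_{a=1}^3\bigl(1-\e(m\Delta_a/\tau)\bigr)} \;,
\ee
where $\kappa$ is the index of the $U(1)$ theory. The error is governed by
\be
\zeta = \max_a\,\max\bigl\{|\e(\Delta_a/\tau)|,\,|\e(\Delta_a/\sigma)|\bigr\} < 1 \;,
\ee
and $\vartheta\in(0,1)$ can be chosen at will, at the price of shrinking the domain.

Our second result concerns the integers $d_N(\ell)$ that count BPS states, with sign, at fixed
values $\ell$ of the four charges seen by the index. For $\ell/N^2$ in an open set described in
Section~\ref{sec: BHs}, we prove that as $N\to\infty$
\be
\label{main micro}
d_N(\ell) = \frac{e^{S_\text{BH}}}{N^3}\,
\Bigl[\,|\cB|\cos\bigl(2\pi Q_3-\arg\cB\bigr) + \cO(N^{-2})\Bigr] \;.
\ee
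Here $S_\text{BH}$ and $Q_3$ are the Bekenstein-Hawking entropy and one of the electric charges
of the black hole with the given $\ell$, while $\cB\neq0$ is an explicit function of $\ell/N^2$.
The black hole has a fixed size in AdS units, and its angular momenta need not be equal.

The obstacle to a proof is that the integrand is complex. Bounding it in absolute value loses a
factor $e^{\cO(N^2)}$, whereas moving a single holonomy away from the others only gains a factor
$e^{-\cO(N)}$. We therefore bound determinants instead of integrands. The integral over a cluster
of holonomies is a superposition of determinants, with total weight bounded uniformly in $N$.
The leading one is the determinant of the discrete Fourier transform, which saturates Hadamard's
inequality. Applying that inequality to all the others then loses only $e^{\cO(N)}$.

We do not compute the size of the domain, and we do not claim that it fills the region of
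dominance proposed in \cite{BM}. In particular, we say nothing about small black holes or about
the location of phase transitions.

Section~\ref{sec: BHs} specifies the black holes we count, and Section~\ref{sec: index} collects
the properties of the integrand. We prove (\ref{main}) in Section~\ref{sec: large N}, and
(\ref{main micro}) in Sections~\ref{sec: micro} and \ref{sec: entropy}. Three appendices contain
the computations with special functions.

\section{Large BPS black holes in AdS$_5$}
\label{sec: BHs}

We use the parameterization of the solutions of \cite{KLR} given in Section~2 of \cite{BM}, with
unit AdS radius and $\nu=\pi/4G_N=N^2/2$. In terms of four real parameters $\mu_{1,2,3}$ and
$\Xi>0$, the electric charges and angular momenta are
\be
\label{BH charges}
\begin{aligned}
Q_1 &= \nu\Bigl[\mu_1+\tfrac12(\mu_1\mu_2+\mu_1\mu_3-\mu_2\mu_3)\Bigr] \qquad\text{and cyclic},\\
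J_{1,2} &= \nu\Bigl[\tfrac12\textstyle\sum_{a<b}\mu_a\mu_b+\mu_1\mu_2\mu_3
+(\Xi^{\pm1}-1)\prod_a(1+\mu_a)\Bigr] \;.
\end{aligned}
\ee
Define $p_{0,1,2}$ as the coefficients of the polynomial
\be
\label{cubic}
\prod\nolimits_a(Q_a+\Lambda)+\nu(J_1-\Lambda)(J_2-\Lambda)
= \Lambda^3+p_2\Lambda^2+p_1\Lambda+p_0 \;.
\ee
The charges (\ref{BH charges}) obey $p_0=p_1p_2$. The solution is a regular black hole if
$p_1>0$ and $\mu_a>\max(\Xi,\Xi^{-1})-1$, and its entropy is \cite{KimLee}
\be
S_\text{BH} = 2\pi\sqrt{p_1} = 2\pi\sqrt{Q_1Q_2+Q_1Q_3+Q_2Q_3-\nu(J_1+J_2)} \;.
\ee

The index is graded by the four integers
\be
\ell_1=J_1+Q_3 \;,\qquad \ell_2=J_2+Q_3 \;,\qquad \ell_3=Q_1-Q_3 \;,\qquad \ell_4=Q_2-Q_3 \;.
\ee
To describe large black holes we introduce a parameter $t>0$ and write
\be
\label{charge scaling}
\ell_{1,2}=N^2t^{-3}\,\hat\ell_{1,2} \;,\qquad\qquad \ell_{3,4}=N^2t^{-1}\,\hat\ell_{3,4} \;.
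\ee
With $(\hat m_1,\hat m_2,\hat m_3)=(2\hat\ell_3-\hat\ell_4,\;2\hat\ell_4-\hat\ell_3,\;
-\hat\ell_3-\hat\ell_4)$, we require
\be
\label{charge region}
\hat\ell_1,\hat\ell_2>0 \;,\qquad\qquad
\hat m_a < \frac{\hat\ell_1+\hat\ell_2}{(4\hat\ell_1\hat\ell_2)^{1/3}} \quad\text{for } a=1,2,3 \;.
\ee
This allows any positive ratio $\ell_1/\ell_2$, but limits the differences among the electric
charges. Some restriction is expected, since it is conjectured in \cite{Grey} that dressed black
holes dominate the index when the charges are too unequal. The parameter $t$ will be small, but
it is kept fixed as $N\to\infty$.

\section{The index and its integrand}
\label{sec: index}

Let $p=\e(\tau)$, $q=\e(\sigma)$ and $y_a=\e(\Delta_a)$, with $\Delta_3$ fixed by
(\ref{Theta}). The index is the trace over BPS states
\be
\cI_N = \Tr\,(-1)^F p^{\ell_1}q^{\ell_2}y_1^{\ell_3}y_2^{\ell_4}
= \sum_{\ell\in\bZ^4} d_N(\ell)\;p^{\ell_1}q^{\ell_2}y_1^{\ell_3}y_2^{\ell_4} \;.
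\ee
It is holomorphic when $\tau,\sigma,\Delta_{1,2,3}$ have positive imaginary parts, and there it
equals \cite{KMMR,DO}
\be
\label{integral}
\cI_N = \frac{\kappa^{N-1}}{N!}\int_{[0,1]^N}\! d^Nu\,\prod_{i\neq j}
\frac{\prod_a\Gamma(\Delta_a+u_{ij})}{\Gamma(u_{ij})} \;,\qquad
\kappa=(p;p)_\infty(q;q)_\infty\prod_a\Gamma(\Delta_a) \;.
\ee
Here $u_{ij}=u_i-u_j$ and $\Gamma$ is the elliptic gamma function of
Appendix~\ref{app: functions}. The integrand only depends on differences, so we have replaced
the torus of $SU(N)$ by that of $U(N)$.

\subsection{The domain of chemical potentials}
\label{sec: domain}

We parameterize the chemical potentials as
\be
\label{scaling}
\tau=t\hat\tau \;,\qquad \sigma=t\hat\sigma \;,\qquad \Delta_a=-x_a+t\hat\Delta_a \;,
\ee
where the $x_a$ are real, $\sum_ax_a=1$ and $\sum_a\hat\Delta_a=\hat\tau+\hat\sigma$. Let $\cD$
be the set of parameters $(\hat\tau,\hat\sigma,x_a,\hat\Delta_a)$ such that
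\be
\label{domain}
\im\hat\tau>0 \;,\quad \im\hat\sigma>0 \;,\quad \im\hat\Delta_a>0 \;,\quad x_a>0 \;,\quad
\im(\hat\tau\hat\sigma)>0 \;.
\ee
We fix an arbitrary compact set $\cK\subset\cD$ and take $t$ below a threshold $t_0$. We also
define
\be
\omega=\sqrt{\frac{i}{\tau\sigma}} \;,\qquad \beta=\frac\sigma\tau+\frac\tau\sigma \;,\qquad
\gamma=\pi t^2\re\omega^2=\frac{\pi\im(\hat\tau\hat\sigma)}{|\hat\tau\hat\sigma|^2}>0 \;,
\ee
with $|\arg\omega|<\pi/4$. This is the branch used in (\ref{def A}).

Until Section~\ref{sec: final} we impose the auxiliary condition
\be
\label{nonres}
\sigma/\tau\notin\bR \;,\qquad |m\sigma-m'\tau|\geq\frac{c_0\,t}{|m|+|m'|}
\quad\text{for all } (m,m')\in\bZ^2\setminus\{0\} \;,
\ee
with some fixed $c_0>0$. The letters $c,C$ denote positive constants that depend only on $\cK$
and $c_0$, and may change from line to line. We will choose two small numbers, first $\delta$ and
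then $\eta$, and after them $t_0$. The symbol $o(1)$ denotes a quantity that vanishes as
$t\to0$, uniformly on $\cK$ and in the integration variables. None of these objects depends
on $N$.

\subsection{Interaction between two holonomies}

We define an even, periodic function $F$ by
\be
\prod_\pm\frac{\prod_a\Gamma(\Delta_a\pm u)}{\Gamma(\pm u)}
= i\,e^{-2\pi i\Theta-\pi i\beta/6}\,F(u) \;.
\ee
We need an exact formula for $F$ at short distance, and a rough bound everywhere.

\paragraph{Short distance.} Set $\tilde p=\e(-1/\tau)$, $\tilde q=\e(\sigma/\tau)$,
$\tilde y_a=\e(\Delta_a/\tau)$ and
\be
\label{def a}
a_m=\frac1{1-\tilde q^{\,m}}\left[1-\frac{\prod_a(1-\tilde y_a^m)}{1-\tilde p^{\,m}}\right] \;.
\ee
A prime on these quantities denotes the exchange $\tau\leftrightarrow\sigma$. From
(\ref{domain}) we have $e^{-C/t}\leq\zeta\leq e^{-c/t}$ and $|\tilde p|\leq\zeta$, while
(\ref{nonres}) gives $|1-\tilde q^{\,m}|\geq c/m$. Therefore
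\be
\label{bound a}
|a_m|,\,|a_m'|\leq(C\zeta)^m \;.
\ee
It follows that there is a $\delta_0>0$, independent of $t$, such that
\be
W(u)=\sum_{m=1}^\infty\frac2m\left[a_m\cos\frac{2\pi mu}\tau+a_m'\cos\frac{2\pi mu}\sigma\right]
\ee
is holomorphic with $|W|\leq1$ on $|u|\leq\delta_0$. In Appendix~\ref{app: functions} we show
that on this disc
\be
\label{short}
F(u)=e^{-\pi\omega^2u^2}\,4\sin\frac{\pi u}\tau\,\sin\frac{\pi u}\sigma\;e^{W(u)} \;,\qquad
\kappa=\omega\,e^{-\pi i\Theta-\pi i\beta/12+W(0)/2} \;.
\ee
Without $W$, this is the integrand of the Chern-Simons theory that appears in the Cardy-like
limit \cite{GHLP1,CK,AM}. The splitting of the interaction into a $\tau$-periodic and a
$\sigma$-periodic part is borrowed from \cite{CJKL}. Although $W$ is small, it is summed over
$\cO(N^2)$ pairs and cannot be dropped. The index becomes
\be
\label{def J}
\kappa\,\cI_N=i^{\frac{N(N-1)}2}e^{-\pi iN^2(\Theta+\beta/12)}\,\cJ \;,\qquad
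\cJ=\frac{\bigl(\omega e^{W(0)/2}\bigr)^N}{N!}\int_{[0,1]^N}\!d^Nu\,\prod_{i<j}F(u_{ij}) \;.
\ee

\paragraph{Long distance.} Let $\|u\|$ be the distance from $u\in\bR$ to the nearest integer.
In Appendix~\ref{app: long} we show that, for any fixed $L$ and for $|\im u|\leq Lt$,
\be
\label{long}
|F(u)|\prod_{u^*:\;|u-u^*|<t}\frac{|u-u^*|}t\;\leq\;\exp\frac{-\gamma V(\re u)+o(1)}{t^2} \;,
\qquad V(u)\geq\min\bigl(\|u\|,x_1,x_2,x_3\bigr)^2 \;.
\ee
Here $u^*$ runs over the poles of the six functions $\Gamma(\Delta_a\pm u)$, with multiplicity.
A disc of radius $\cO(t)$ centered on the real axis contains a bounded number of them, and they
all satisfy $|\im u^*|\geq ct$. Hence for real $u$ the product over poles can be omitted.

\section{The large $N$ limit}
\label{sec: large N}

We fix $\vartheta<\vartheta'<1$ and a window $[-\delta,\delta]$ with
$\delta\leq\min(\frac{\delta_0}2,\frac16,x_1,x_2,x_3)$. We first study a cluster of holonomies
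inside the window, in an external field. We then show that the integral localizes on clusters,
and finally bound the effect of holonomies that lie outside the window. The outcome is stated in
Section~\ref{sec: final}.

\subsection{Contribution of a cluster}
\label{sec: cluster}

For $n$ holonomies let $X_i=\e(u_i/\tau)$, $X_i'=\e(-u_i/\sigma)$ and $\rho_i=\frac{n+1}2-i$.
Let $D_{\lambda+\rho}(X)=\det\bigl(X_i^{\lambda_l+\rho_l}\bigr)$, so that
$\chi_\lambda=D_{\lambda+\rho}/D_\rho$ are the characters of $U(n)$. We only need dominant
weights $\lambda$ with $\sum_i\lambda_i=0$, and we write $|\lambda|=\sum_i|\lambda_i|$. Then
\be
\prod_{i<j}4\sin\frac{\pi u_{ij}}\tau\sin\frac{\pi u_{ij}}\sigma=D_\rho(X)D_\rho(X') \;,\qquad
e^{\frac12\sum_{i,j}W(u_{ij})}=f(X)\,f'(X') \;,
\ee
where
\be
\label{def f}
f=\exp\sum_{m\geq1}\frac{a_m}m\,T_mT_{-m}
=\sum_\alpha\frac{a_\alpha}{z_\alpha}\,T_\alpha T_{-\alpha} \;,\qquad T_m=\sum_iX_i^m \;.
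\ee
The sum is over partitions $\alpha$, with $a_\alpha=\prod_ia_{\alpha_i}$ and
$T_{\pm\alpha}=\prod_iT_{\pm\alpha_i}$, and $z_\alpha$ is the order of the centralizer of a
permutation of cycle type $\alpha$. Given $g=\sum g_\lambda\chi_\lambda$,
$g'=\sum g'_\lambda\chi_\lambda$ and a function $h(u)$, we define
\be
Z_n[h;g,g']=\frac1{n!}\int_{[-\delta,\delta]^n}\prod_{i=1}^n
\Bigl(\omega\,e^{-\pi n\omega^2u_i^2}\,h(u_i)\,du_i\Bigr)\,D_\rho(X)g(X)\,D_\rho(X')g'(X')
\ee
and $Z_n[h]=Z_n[h;f,f']$. The natural unit for these integrals is
\be
Z_n^0=(-i)^{\frac{n(n-1)}2}\,e^{\pi i\beta(n^2-1)/12} \;.
\ee

\paragraph{A stability bound.} We claim that there are constants $K$ and $C_1$, depending only
on $\cK$, with the following property. Let $Kt\leq\delta$. Suppose that $h$ is continuous on the
window, holomorphic on the disc $|u|\leq Kt$, and that
\be
\label{hyp}
|h(u)|\leq M \quad\text{on the disc} \;,\qquad
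|h(u)|\leq M\,e^{\gamma nu^2/2t^2} \quad\text{on the window} \;.
\ee
Then, for every $n\geq1$,
\be
\label{stability}
\bigl|Z_n[h;g,g']\bigr|\leq(CM)^n\,\|g\|\,\|g'\|\,|Z_n^0| \;,\qquad\qquad
\|g\|\equiv\sum_\lambda|g_\lambda|\,e^{C_1\delta|\lambda|/t} \;.
\ee

To prove it we expand in characters. For $C_1$ large and finite norms, the expansion converges
uniformly on the window. Andr\'eief's identity gives
\be
\label{andreief}
\begin{aligned}
Z_n[h;g,g'] &=\sum_{\lambda,\lambda'}g_\lambda\,g'_{\lambda'}\,
\det_{i,l}E(\lambda_i+\rho_i,\,\lambda_l'+\rho_l) \;,\\
E(j,j') &=\omega\int_{-\delta}^\delta\!du\;e^{-\pi n\omega^2u^2}\,
\e\Bigl(\frac{ju}\tau-\frac{j'u}\sigma\Bigr)\,h(u) \;.
\end{aligned}
\ee
We can now use a different contour for each matrix element. The exponent in $E(j,j')$ is
\be
\label{square}
-\pi n\omega^2(u-\hat u)^2+\frac{\pi i}n\Bigl(\frac\sigma\tau j^2+\frac\tau\sigma j'^2-2jj'\Bigr) \;,
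\qquad \hat u=\frac{\sigma j-\tau j'}n \;.
\ee
For $|j|\leq2n$ let $w_j=|e^{\pi i\sigma j^2/n\tau}|$, and similarly $w'_j$. If
$|j|,|j'|\leq2n$, then $|\hat u|\leq Ct$. We replace the part $[-Kt,Kt]$ of the contour by two
straight segments that meet at $\hat u$. If $K$ is large enough, $u-\hat u$ is so close to the
real direction that
\be
\pi\re\bigl[\omega^2(u-\hat u)^2\bigr]\geq\tfrac78\,\gamma\,|u-\hat u|^2/t^2
\ee
on the whole contour, and moreover $u^2\leq\frac54|u-\hat u|^2$ for real $|u|\geq Kt$. By
(\ref{hyp}), the integrand is then at most $M\,w_jw'_{j'}\,e^{-\gamma n|u-\hat u|^2/4t^2}$. Since
$|\omega|\leq C/t$,
\be
\label{entry}
|E(j,j')|\leq CM\,n^{-1/2}\,w_j\,w'_{j'} \;.
\ee
If $|j|$ or $|j'|$ exceeds $2n$ we keep the real contour, which gives the bound
$CMn^{-1/2}e^{C\delta(|j|+|j'|)/t}$. The weights defined so far are at least $e^{-Cn}$, and
$t\leq\delta$. Therefore (\ref{entry}) holds for all $j,j'$ if for $|j|>2n$ we set
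$w_j=w_j'=e^{C\delta|j|/t}$ with a large enough $C$.

We extract the weights from rows and columns and apply Hadamard's inequality:
\be
\bigl|\det E\bigr|\leq(CM)^n\prod_iw_{\lambda_i+\rho_i}\,w'_{\lambda_i'+\rho_i} \;.
\ee
For $j=\lambda_i+\rho_i$ there are two possibilities. If $|j|\leq2n$, then
$|j^2-\rho_i^2|\leq3n|\lambda_i|$. Otherwise $|\lambda_i|\geq|j|/2\geq n$. In both cases
$w_j\leq w_{\rho_i}e^{C_1\delta|\lambda_i|/t}$ for a suitable $C_1$. Finally
$\sum_i\rho_i^2=n(n^2-1)/12$ implies $\prod_iw_{\rho_i}w'_{\rho_i}=|Z_n^0|$, and
(\ref{stability}) follows.

\paragraph{The norm of the interaction.} Let $\alpha$ be a partition of $m$. The weights that
appear in $T_\alpha T_{-\alpha}$ have $|\lambda|\leq2m$ and $|\lambda_i|\leq m$. They are
labeled by pairs of partitions of equal size, at most $m$, so there are at most $4^m$ of them.
By the Frobenius formula and the orthogonality of characters, the sum of the squares of their
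coefficients is
\be
\int_{U(n)}\!dU\;|T_{\alpha\cup\alpha}|^2\;\leq\;z_{\alpha\cup\alpha}\;\leq\;4^mz_\alpha^2 \;.
\ee
The Cauchy-Schwarz inequality gives
$\|T_\alpha T_{-\alpha}\|\leq(4e^{2C_1\delta/t})^mz_\alpha$. Let $f_m$ be the part of
(\ref{def f}) with $|\alpha|=m$, which has at most $2^m$ terms. Using (\ref{bound a}),
\be
\label{norm f}
\|f_m\|\leq\bigl(C\zeta\,e^{2C_1\delta/t}\bigr)^m\leq\zeta^{\vartheta'm} \;,
\ee
and the same holds for $f'$. Since $\zeta\leq e^{-c/t}$, the last inequality is true for small
$t$ provided that $\delta$ is small enough. This fixes $\delta$. In particular
$\|f\|,\|f'\|\leq2$ for every $n$.

\paragraph{The cluster without external field.} Now take $n=N$ and $h=1$. By (\ref{stability})
and (\ref{norm f}), we can replace $f$ by $f_{<N}=\sum_{m<N}f_m$, and likewise $f'$, with an
error at most $C^N\zeta^{\vartheta'N}|Z_N^0|$. Only matrix elements with $|j|,|j'|\leq2N$ remain.
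Extending their integrals to $\bR$ changes them by at most
$CN^{-1/2}w_jw'_{j'}e^{-c\delta^2N/t^2}$. We change one row at a time and use Hadamard's
inequality again. The resulting error is at most $C^Ne^{-c\delta^2N/t^2}|Z_N^0|$, which is
smaller than the previous one.

By (\ref{square}), the extended matrix elements are
$N^{-1/2}e^{\pi i(\sigma j^2/\tau+\tau j'^2/\sigma)/N}\,\e(-jj'/N)$. A shift $j\to j+N$
multiplies the last factor by $(-1)^{N+1}$. The determinant thus vanishes unless
\be
\label{orbit}
\lambda+\rho=\varpi(\rho)+N\xi \qquad\text{with}\qquad \varpi\in S_N \;,\quad \xi\in\bZ^N \;,\quad
\textstyle\sum_i\xi_i=0 \;,
\ee
and similarly for $\lambda'$. The signs due to the shifts cancel because $\sum_i\xi_i=0$. Define
a linear functional by
\be
\label{functional}
\langle\chi_\lambda\rangle=\operatorname{sign}(\varpi)\;\tilde q^{\,[(\lambda+\rho)^2-\rho^2]/2N}
\ee
if (\ref{orbit}) holds, in which case the exponent is an integer, and by
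$\langle\chi_\lambda\rangle=0$ otherwise. The Vandermonde formula gives
\be
\det_{i,l}\e\Bigl(-\frac{\rho_i\rho_l}N\Bigr)=\prod_{i<l}\Bigl(-2\sqrt{-1}\,\sin\frac{\pi(l-i)}N\Bigr)
=\bigl(-\sqrt{-1}\,\bigr)^{\frac{N(N-1)}2}N^{N/2} \;,
\ee
so the double sum (\ref{andreief}) factorizes into
$Z_N^0\,\langle f_{<N}\rangle\,\langle f'_{<N}\rangle'$. In Appendix~\ref{app: CT} we show that
\be
\label{wick}
\langle T_\alpha T_{-\alpha}\rangle=z_\alpha\prod_i\bigl(1-\tilde q^{\,\alpha_i}\bigr)
\qquad\text{for } |\alpha|<N \;.
\ee
These factors cancel the denominators in (\ref{def a}), and we obtain
\be
\langle f_{<N}\rangle=\sum_{|\alpha|<N}\prod_ia_{\alpha_i}\bigl(1-\tilde q^{\,\alpha_i}\bigr)
=\prod_{m\geq1}\frac1{1-a_m(1-\tilde q^{\,m})}+\cO\bigl((C\zeta)^N\bigr) \;.
\ee
The infinite product is $G_\tau$. We conclude that
\be
\label{cluster value}
Z_N[1]=Z_N^0\,\Bigl[G_\tau G_\sigma+\cO\bigl(C^N\zeta^{\vartheta'N}\bigr)\Bigr] \;.
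\ee

\subsection{Fixing the center of mass}

The integrand of $\cJ$ is invariant under a common shift of the holonomies. We fix this freedom
with a Gaussian weight, which will cancel the center-of-mass term in $\sum_{i<j}u_{ij}^2$.

Let $\psi$ be the odd, periodic triangle wave with $\psi(u)=u$ for $|u|\leq\frac14$ and slope
$\dot\psi=\pm1$. We call a holonomy \emph{stray} if $\|u_i\|>\delta$. For $0<\eta\leq\delta/4$ we
set
\be
\Phi(u)=\omega\,e^{-\pi\omega^2\Psi(u)^2}\sum_i\dot\psi(u_i) \;,\qquad\qquad
\Psi(u)=\sum_i\psi(u_i) \;,
\ee
if at most $\eta N$ holonomies are stray, and $\Phi(u)=0$ otherwise. Let $\cJ_\Phi$ be the
integral $\cJ$ with $\Phi$ inserted. By shift invariance we may equally insert the average
$\overline\Phi(u)=\int_0^1d\bar u\;\Phi(u_1-\bar u,\dots,u_N-\bar u)$, which obeys
$|\overline\Phi|\leq CN/t$. There are two kinds of configurations.

Suppose first that all but at most $\eta N$ of the holonomies lie within $\delta/4$ of some
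point, which we take to be $0$. The condition on stray holonomies is then met for
$|\bar u|\leq\delta/2$ and fails for $\|\bar u\|>5\delta/4$. In the intermediate range,
$\Psi(u-\bar u)$ has the sign of $-\bar u$ and
\be
|\Psi(u-\bar u)|\geq(1-\eta)N\,\frac\delta4-\frac{\eta N}4\geq\frac{N\delta}8 \;.
\ee
For $|\bar u|\leq\delta/2$ we have
$\Phi\,d\bar u=-\omega e^{-\pi\omega^2\Psi^2}d\Psi$, whose integral over the real line is
normalized. Hence
$|\overline\Phi-1|\leq(CN/t)\,e^{-\gamma\delta^2N^2/64t^2}$, while (\ref{long}) gives
$\prod|F(u_{ij})|\leq e^{o(1)N^2/t^2}$.

In all other configurations, every holonomy is at distance larger than $\delta/4$ from more than
$\eta N$ others. Then $\sum_{i<j}V(u_{ij})\geq\eta\delta^2N^2/32$, and by (\ref{long}) the
integrand itself is small. Since $|Z_N^0|\geq e^{-CN^2}$, the two cases together give, for
small $t$,
\be
\label{gauge fixing}
|\cJ-\cJ_\Phi|\leq|Z_N^0|\;e^{-c\eta\delta^2N^2/t^2} \;.
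\ee

We now split $\cJ_\Phi=\sum_{k\leq\eta N}\cJ_k$ according to the number $k$ of stray holonomies,
which we call $v_1,\dots,v_k$. For the other $n=N-k$ we use (\ref{short}) and
$\sum_{i<j}u_{ij}^2=n\sum_iu_i^2-(\sum_iu_i)^2$. The last term is canceled by $\Phi$. With
$\Psi_v=\sum_l\psi(v_l)$ we find
\be
\label{Jk}
\cJ_k=\frac{\bigl(\omega e^{W(0)/2}\bigr)^k}{k!}\int_{\|v_l\|>\delta}\!d^kv\,
\prod_{l<l'}F(v_l-v_{l'})\;\omega\,e^{-\pi\omega^2\Psi_v^2}
\Bigl(n+\sum_l\dot\psi(v_l)\Bigr)\,Z_n[H] \;,
\ee
where the stray holonomies act on the cluster through the external field
\be
H(u)=e^{-2\pi\omega^2\Psi_vu}\prod_{l=1}^kF(u-v_l) \;.
\ee
In particular $\cJ_0=N\omega\,Z_N[1]$.

\subsection{Contribution of stray holonomies}

Let $k\geq1$. We cannot apply (\ref{stability}) to $H$ directly, because $H$ may have poles in
the disc. We will cancel them with zeros taken from the Vandermonde determinant.

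\paragraph{Removing the poles.} Let $u_1^*,\dots,u_r^*$ be the poles of the functions
$\Gamma\bigl(\Delta_a\pm(u-v_l)\bigr)$ in $|u|\leq(K+1)t$, with multiplicity. We have
$r\leq Ck$, and we take $\eta$ so small that $k+r\leq N/2$. The function
\be
\Pi(u)=\prod_{b=1}^r\bigl(\e(u/\tau)-\e(u_b^*/\tau)\bigr)
\ee
is a monic polynomial of degree $r$ in $X$, and $H\Pi$ is holomorphic on the disc. In the
Vandermonde determinant $\operatorname{Van}(X)$ we can replace the basis $1,X,\dots,X^{n-1}$ by
$1,\dots,X^{r-1},\Pi,X\Pi,\dots,X^{n-r-1}\Pi$. The Laplace expansion then reads
\be
\operatorname{Van}(X)=\sum_{|S|=r}\pm\operatorname{Van}(X_S)\,\operatorname{Van}(X_{S^c})
\prod_{i\notin S}\Pi(u_i) \;.
\ee
We substitute this in $D_\rho(X)=\operatorname{Van}(X)\prod_iX_i^{-(n-1)/2}$. The rest of the
integrand of $Z_n[H]$ is antisymmetric, so all subsets $S$ contribute equally. Calling
$s_1,\dots,s_r$ the holonomies in $S$, we obtain
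\be
\label{laplace}
Z_n[H]=\frac1{r!}\int_{[-\delta,\delta]^r}\prod_{b=1}^r
\Bigl(\omega\,e^{-\pi n\omega^2s_b^2}H(s_b)\,ds_b\Bigr)\;R(s)\;Z_{n-r}[h_s] \;,
\ee
where
\be
\label{hs}
h_s(u)=H(u)\,\Pi(u)\times\e\Bigl(-\frac{ru}{2\tau}\Bigr)\,e^{-\pi r\omega^2u^2}
\prod_{b=1}^r2\sin\frac{\pi(u-s_b)}\sigma\;e^{W(u-s_b)}
\ee
and, up to a constant phase,
\be
R(s)=\operatorname{Van}(X_S)\prod_b\e\Bigl(-\frac{(n-1)s_b}{2\tau}\Bigr)
\prod_{b<b'}2\sin\frac{\pi(s_b-s_{b'})}\sigma\;e^{\frac12\sum_{b,b'}W(s_b-s_{b'})} \;.
\ee
Bounding each factor separately gives $|R(s)|\leq e^{CrN/t}$.

\paragraph{The estimate.} On the window and on the disc we have
$V(\re u-v_l)\geq\delta^2-2\delta|u|$, and $|\Psi_v|\leq k/4$. Each factor of $\Pi$ is at most
$C\min(1,|u-u_b^*|/t)$ on the disc, and at most $e^{C/t}$ on the window. The factors after the
cross in (\ref{hs}) are at most $e^{Cr/t}$ on both. Hence (\ref{long}) implies
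\be
\label{bound hs}
|h_s(u)|\leq\exp\frac{k\,\bigl(-\gamma\delta^2+C|u|+o(1)\bigr)}{t^2}
\ee
on the window and on the disc, and $H$ obeys the same bound on the window. Since $n-r\geq N/2$
and $k\leq\eta N$,
\be
Ck|u|\leq\tfrac12\gamma(n-r)u^2+C^2\eta k/\gamma \;.
\ee
We fix $\eta$ so that $C^2\eta/\gamma\leq\gamma\delta^2/4$. On the disc $|u|=o(1)$. Thus for
small $t$ the function $h_s$ satisfies (\ref{hyp}), at rank $n-r$, with
\be
M=e^{-\gamma\delta^2k/2t^2} \;.
\ee
Each of the $r$ integrals in (\ref{laplace}) contributes at most $CM$. Using (\ref{stability})
and $|Z^0_{n-r}|\leq e^{CkN}|Z_N^0|$, we get
\be
\bigl|Z_n[H]\bigr|\leq(CM)^n\,e^{CkN/t}\,|Z_N^0|
\leq|Z_N^0|\,\exp\Bigl[-\Bigl(\frac{\gamma\delta^2}4-o(1)\Bigr)\frac{kN}{t^2}\Bigr] \;.
\ee
By (\ref{long}), the other factors in (\ref{Jk}) are at most $N|\omega|\,e^{o(1)k^2/t^2}$. Summing
over $k$,
\be
\label{stray}
\sum_{k\geq1}|\cJ_k|\leq N\,|\omega Z_N^0|\;e^{-c\delta^2N/t^2} \;.
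\ee

\subsection{Final result}
\label{sec: final}

For small $t$, the exponentials in (\ref{gauge fixing}) and (\ref{stray}) are smaller than
$\zeta^N$, and $G_\tau G_\sigma$ is close to 1. Together with (\ref{cluster value}) this gives
\be
\cJ=N\omega\,Z_N^0\,G_\tau G_\sigma\,(1+\epsilon_N) \;,\qquad\qquad
|\epsilon_N|\leq C^N\zeta^{\vartheta'N} \;.
\ee
When we substitute in (\ref{def J}), the phase of $Z_N^0$ and the term $\beta N^2$ cancel. What
remains is the expression in (\ref{main}).

We still have to remove the condition (\ref{nonres}), which excludes for instance
$\tau=\sigma$. Let (\ref{main}) be the definition of $\epsilon_N$. Since $\cA$ is holomorphic and
non-zero, $\epsilon_N$ is holomorphic in $b=\sigma/\tau$ at fixed $\tau,\Delta_1,\Delta_2$. Around
any point of $\cK$, take a small compact neighborhood in $\cD$ in which $b$ ranges over a
rectangle, independently of the other parameters. Choose the horizontal sides off the real axis,
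and the vertical sides at quadratic irrational values of $\re b$. On the boundary of the
rectangle, for $m\neq0$,
\be
|mb-m'|\geq\max\bigl(|m\im b|,\,|m\re b-m'|\bigr)\geq c/|m|
\ee
by Liouville's inequality. Thus (\ref{nonres}) holds there with a fixed $c_0$, except at up to
two real points, to which the bound on $\epsilon_N$ extends by continuity. The maximum principle
carries the bound to the interior, with $\zeta$ replaced by its maximum on the boundary.

As $t\to0$, $t\log\zeta$ tends uniformly to a continuous negative function on $\cD$. In a small
enough neighborhood and for small $t$, both the variation of $\zeta$ and the factor $C^N$ are
therefore absorbed by lowering $\vartheta'$ to $\vartheta$. Finitely many neighborhoods cover
$\cK$, and we have proved the following.

\medskip\noindent
\emph{For every compact set $\cK\subset\cD$ and every $0<\vartheta<1$ there is a $t_0>0$ such
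that, for all chemical potentials (\ref{scaling}) with parameters in $\cK$ and $0<t\leq t_0$, and
for all $N\geq1$,}
\be
\label{final}
\left|\,\frac{\cI_N}{N\,\cA\;e^{-\pi iN^2\Theta}}-1\,\right|\leq\zeta^{\vartheta N} \;.
\ee

\medskip\noindent
In particular the index has no zeros in this domain at any rank, and $\log\cI_N$ has no
corrections in powers of $1/N$. The result extends to all images of the domain under integer
shifts of the chemical potentials and under complex conjugation of the fugacities.

\subsection{Comparison with previous literature}

At $\tau=\sigma$ our domain lies in the ``1$^\text{st}$ case'' of \cite{BM}, with
$[\Delta_a]_\tau=\Delta_a$ in their notation, and the exponent in (\ref{final}) is that of their
basic solution. The prefactor reduces to $\cA=e^{\pi i/12}\,G_\tau^2/(\tau\kappa)$. This agrees,
including the phase, with eqn.~(1.7) of \cite{Mamroud}, where $G_\tau^2$ comes from the Jacobian
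of the BA equations. The two computations are independent. In \cite{Mamroud} the formula is
derived for one BA solution, and it is attributed to the index under the assumption that the
others do not interfere. Our result shows that, in our domain, the sum of everything else
(continuous families included) is indeed exponentially smaller.

For $\tau\neq\sigma$ the exponent agrees with the contributions found in
\cite{BCSZZ,Colombo,CJKL}. The saddle points $\hat u$ of the matrix elements with
$\lambda=\lambda'=0$ fill the parallelogram of \cite{CJKL}. Any term of the BA formula that is
exponentially larger, such as those found in \cite{AMNW}, must cancel whenever it occurs in our
domain. We have not found the factor $G_\tau G_\sigma$ for $\tau\neq\sigma$ in the literature.

The factor $N$ is the degeneracy due to the center symmetry \cite{GHLP1,CK,CE}. The quantity
$\zeta^N$ is, at $\tau=\sigma$, the weight of the lightest wrapped D3-brane of \cite{ABMM}. We
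therefore do not expect (\ref{final}) to hold with $\vartheta>1$.

\section{Microcanonical degeneracies}
\label{sec: micro}

Let $\bz=(\tau,\sigma,\Delta_1,\Delta_2)$. The degeneracies are the Fourier coefficients
\be
\label{fourier}
d_N(\ell)=\int_{[0,1]^4}\!d^4(\re\bz)\;\cI_N(\bz)\;\e(-\bz\cdot\ell) \;,
\ee
at any fixed $\im\bz$ in the domain of convergence. We take charges (\ref{charge scaling}) with
$\hat\ell$ in a compact subset of (\ref{charge region}), on which the constants now depend. We
choose the torus to pass through a critical point of
\be
\cS(\bz)=-\pi i\,\Theta-2\pi i\,\bz\cdot\ell/N^2 \;.
\ee
Since (\ref{final}) only covers part of that torus, we also need a bound on the rest.

\paragraph{The critical point.} The equations $\partial\cS=0$ read
\be
\label{crit}
\frac{\ell_1}\nu=\frac\Theta\tau-\frac\Theta{\Delta_3} \;,\quad
\frac{\ell_2}\nu=\frac\Theta\sigma-\frac\Theta{\Delta_3} \;,\quad
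\frac{\ell_3}\nu=\frac\Theta{\Delta_3}-\frac\Theta{\Delta_1} \;,\quad
\frac{\ell_4}\nu=\frac\Theta{\Delta_3}-\frac\Theta{\Delta_2} \;.
\ee
In the variables (\ref{scaling}) with $x_a=\frac13$ they are analytic in $t$, and at $t=0$ they
become
\be
\hat\ell_1=-\frac1{54\hat\tau^2\hat\sigma} \;,\quad
\hat\ell_2=-\frac1{54\hat\tau\hat\sigma^2} \;,\quad
\hat\ell_3=\frac{\hat\Delta_3-\hat\Delta_1}{6\hat\tau\hat\sigma} \;,\quad
\hat\ell_4=\frac{\hat\Delta_3-\hat\Delta_2}{6\hat\tau\hat\sigma} \;.
\ee
These have the non-degenerate solution
\be
\label{crit leading}
\hat\ell_1\hat\tau=\hat\ell_2\hat\sigma=e^{\pi i/3}\Bigl(\frac{\hat\ell_1\hat\ell_2}{54}\Bigr)^{1/3} \;,
\qquad \hat\Delta_a=\frac{\hat\tau+\hat\sigma}3-2\hat\tau\hat\sigma\,\hat m_a \;.
\ee
The inequalities on $\hat m_a$ in (\ref{charge region}) say precisely that $\im\hat\Delta_a>0$.
By the implicit function theorem, (\ref{crit leading}) extends for small $t$ to an exact critical
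point $\bz_*$ with parameters in $\cD$. We set $\im\bz=\im\bz_*$ and
$\cT=4\pi^2\im\tau\im\sigma$. At the critical point
\be
\label{target}
\cT\re(-\pi i\Theta)=\frac{\sqrt3\,\pi^3}{18}+o(1)>2.9 \;.
\ee

\paragraph{Far from the critical point.} The integral (\ref{integral}) can also be written as
\cite{KMMR}
\be
\cI_N=\int\!dU\,\exp\sum_{m\geq1}\frac{\iota_m}m\bigl(|\Tr U^m|^2-1\bigr) \;,\qquad
\iota_m=1-\frac{\prod_a(1-y_a^m)}{(1-p^m)(1-q^m)} \;,
\ee
with the normalized Haar measure. We have $|1-p^m|\geq1-|p|^m$, similarly for $q$, and
$|(1-p^m)(1-q^m)\iota_m|\leq Ce^{-cmt}$. Therefore, uniformly on the torus,
$\cT|\iota_m|\leq C/m^2$ for all $m$ and $\cT|\iota_m|\leq8/m^2+o(1)$ for each $m$. Since
$\sum_{m\geq2}8/m^3<1.62$,
\be
\log|\cI_N|\leq\frac{N^2}\cT\Bigl[\max(\cT\re\iota_1,0)+1.62+o(1)\Bigr]+\frac C\cT \;.
\ee
Wherever $\cT\re\iota_1\leq1$ the bracket is less than $2.7$. By (\ref{target}), that part of the
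torus contributes to (\ref{fourier}) at most $|e^{N^2\cS(\bz_*)}|\,e^{-cN^2/t^2}$ at large $N$.

Suppose instead that $\cT\re\iota_1>1$. Then $|1-p|\,|1-q|\leq Ct^2$, and each factor is at
least $ct$. Hence $\tau,\sigma=\cO(t)$ after integer shifts. Let $\varphi_{1,2}$ be their
arguments, and write $\re\Delta_a=-x_a+\frac13\re(\tau+\sigma)$ modulo 1, with $0\leq x_a<1$. The
sum $\sum_ax_a$ is an integer, and
\be
\cT\re\iota_1=-8\,(-1)^{\sum_ax_a}\,\Omega\prod_a\sin\pi x_a+o(1) \;,\qquad
\Omega=\sin\varphi_1\sin\varphi_2\sin(\varphi_1+\varphi_2) \;.
\ee
For small $t$, such points thus belong to the set
\be
\cM=\Bigl\{\;\textstyle\sum_ax_a=1 \;,\quad \Omega\prod_a\sin\pi x_a\geq\frac1{16}\;\Bigr\}
\ee
or to its image under $\bz\to-\bar\bz$, which has $\sum_ax_a=2$. The two sets are disjoint and
give complex conjugate contributions to (\ref{fourier}).

\paragraph{Near the critical point.} The points of $\cM$ have parameters in a compact subset of
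$\cD$ that does not depend on $t$, so (\ref{final}) applies on all of $\cM$. There
\be
\cT\re(-\pi i\Theta)\;\longrightarrow\;4\pi^3x_1x_2x_3\,\Omega \qquad\text{as } t\to0 \;,
\ee
uniformly together with two derivatives. In the coordinates $(x_1,x_2,\varphi_1,\varphi_2)$ the
logarithm of the limit has negative definite Hessian. In the same coordinates $\cM$ is convex,
being a superlevel set of a log-concave function. It follows that, for small $t$, the interior
critical point $\bz_*$ is the unique maximum of $\re\cS$ on $\cM$, and that it is
non-degenerate. Laplace's method at fixed $t$ then gives
\be
\label{laplace result}
d_N(\ell)=\frac1{N^3}\re\Bigl[\cB\;e^{N^2\cS(\bz_*)}\bigl(1+\cO(N^{-2})\bigr)\Bigr] \;,\qquad
\cB=\frac{8\pi^2\,\cA}{\sqrt{\det(-\partial^2\cS)}}\,\bigg|_{\bz_*} \;.
\ee
The matrix $-\partial^2\cS$ has positive definite real part, and the branch of the square root is
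the one fixed by the Gaussian integral.

\section{Black hole entropy from the degeneracies}
\label{sec: entropy}

It remains to identify the exponent in (\ref{laplace result}). The algebra is that of
\cite{HHZ,CCMM}, which we follow.

\paragraph{The critical value.} By (\ref{crit}), the three numbers $-\nu\Theta/\Delta_a$ have the
same imaginary part at $\bz_*$. We can therefore define real numbers $Q_a$, $J_i=\ell_i-Q_3$ and
an imaginary number $\Lambda$ such that
\be
Q_a+\Lambda=-\frac{\nu\Theta}{\Delta_a} \;,\qquad J_1-\Lambda=\frac{\nu\Theta}\tau \;,\qquad
J_2-\Lambda=\frac{\nu\Theta}\sigma \;.
\ee
These relations make $\Lambda$ a root of (\ref{cubic}). From (\ref{crit leading}),
\be
\label{Q leading}
Q_a+\Lambda=\frac{\nu\,e^{\pi i/3}}{9|\tau\sigma|}\bigl(1+\cO(t)\bigr) \;,
\ee
so $\im\Lambda>0$. The imaginary and real parts of the cubic equation give $\Lambda=i\sqrt{p_1}$
with $p_1>0$, and $p_0=p_1p_2$. Moreover (\ref{crit}) and the constraint in (\ref{Theta}) imply
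$\nu\Theta+\bz_*\cdot\ell=-\nu\Theta/\Delta_3$. Thus
\be
\label{critical value}
N^2\cS(\bz_*)=-2\pi i\,(Q_3+\Lambda)=2\pi\sqrt{p_1}-2\pi i\,Q_3 \;.
\ee

\paragraph{The black hole.} Let us check that $Q_a,J_i$ are the charges of a regular solution.
At large $\mu_a$, the first line of (\ref{BH charges}) is an invertible linear system for the
products $\mu_a\mu_b$. By (\ref{Q leading}) and the implicit function theorem, it has a solution
$\mu_a=\frac13|\tau\sigma|^{-1/2}\bigl(1+\cO(t)\bigr)$. We then fix $\Xi$ by
$J_1-J_2=\nu(\Xi-\Xi^{-1})\prod_a(1+\mu_a)$. Both $\Xi$ and $\Xi^{-1}$ stay bounded as $t\to0$.
Hence the inequality on the $\mu_a$ holds, and the solution has positive angular momenta.

This solution shares with our charges the values of $Q_a$ and $J_1-J_2$, and both obey
$p_0=p_1p_2$. At fixed $Q_a>0$ and $J_1-J_2$, the function $p_0-p_1p_2$ is strictly increasing in
$J_1+J_2>0$. The two sets of charges therefore coincide, and $2\pi\sqrt{p_1}=S_\text{BH}$.
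Substituting (\ref{critical value}) in (\ref{laplace result}) we arrive at the second result.

\medskip\noindent
\emph{For every compact subset of (\ref{charge region}) there is a $t_0>0$ such that
(\ref{main micro}) holds as $N\to\infty$ for integer charges of the form (\ref{charge scaling}),
uniformly for $\hat\ell$ in that subset and $t$ in any compact subinterval of $(0,t_0]$.}

\medskip
Oscillations of the index due to a pair of conjugate saddles were pointed out in \cite{ACKKN}
(see also \cite{Murthy}). The cosine can be small for particular charges, but not for two
consecutive ones. Indeed, the derivative of (\ref{critical value}) with respect to $\ell_1$ is
$-2\pi i\tau_*$. Passing from $\ell$ to $\ell'=\ell+(1,0,0,0)$ thus advances the phase by
$2\pi\re\tau_*+\cO(N^{-2})$, where $0<\re\tau_*<\frac12$. It follows that
\be
\log\,\max\bigl(|d_N(\ell)|,\,|d_N(\ell')|\bigr)=S_\text{BH}-3\log N+\cO(1) \;.
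\ee
The number of BPS states in a charge sector is at least $|d_N|$. The theory therefore has enough
states, in these two sectors together, to account for the entropy of the black hole. As usual,
the index gives no upper bound on the number of states counted without sign.

\subsection{Example: the Gutowski-Reall black holes}

Take $\mu_a=\mu$ and $\Xi=1$, so that $\ell_1=\ell_2=\frac12N^2\mu(1+\mu)^2$ and
$\ell_3=\ell_4=0$. The condition (\ref{charge region}) is satisfied. Hence there is a $\mu_0$,
independent of $N$, such that for $\mu$ in any compact subset of $[\mu_0,\infty)$
\be
d_N(\ell)=\frac{e^{\pi N^2\sqrt{\mu^3+3\mu^4/4}}}{N^3}\,
\Bigl[\,|\cB|\cos\Bigl(\pi N^2\bigl(\mu+\tfrac12\mu^2\bigr)-\arg\cB\Bigr)+\cO(N^{-2})\Bigr] \;.
\ee

The corresponding chemical potentials are $\sigma=\tau$ and $\Delta_a=(2\tau-1)/3$. On this line
(\ref{final}) becomes
\be
\cI_N=\frac{N\,e^{\pi i/12}\,G_\tau^2}{\tau\,\kappa}\,
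\exp\Bigl[-\pi iN^2\,\frac{(2\tau-1)^3}{27\tau^2}\Bigr]\,\bigl(1+\epsilon_N\bigr) \;,
\ee
valid in any closed subsector of $0<\arg\tau<\pi/2$ up to a radius that does not depend on $N$.
In \cite{BM} the same exponential was proposed to dominate in the half-disc
$\re\tau>3|\tau|^2$, which contains the black holes with $\mu>2/3$. We have proved this near the
corner $\tau=0$ of the half-disc, along every direction that points into it. Whether dominance
persists down to $\mu=2/3$ remains open.

\appendix

\section{Special functions}
\label{app: functions}

We use $(z;q)_\infty=\prod_{m\geq0}(1-zq^m)$,
$\theta_0(u;\tau)=\bigl(\e(u);p\bigr)_\infty\bigl(p\,\e(-u);p\bigr)_\infty$ and
\be
\label{def Gamma}
\Gamma(u)=\Gamma(u;\tau,\sigma)=\prod_{m,m'\geq0}\frac{1-p^{m+1}q^{m'+1}\e(-u)}{1-p^mq^{m'}\e(u)}
=\exp\sum_{m\geq1}\frac{\e(mu)-\e\bigl(m(\tau+\sigma-u)\bigr)}{m(1-p^m)(1-q^m)} \;,
\ee
where the series converges for $0<\im u<\im(\tau+\sigma)$. From the product one finds
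\be
\label{shift}
\Gamma(u+\tau)=\theta_0(u;\sigma)\,\Gamma(u) \;,\qquad\qquad
\frac1{\Gamma(u)\Gamma(-u)}=\theta_0(u;\sigma)\,\theta_0(-u;\tau) \;.
\ee

\paragraph{Modular transformations.} The classical transformations are
\be
\label{modular theta}
\begin{aligned}
(p;p)_\infty &=(-i\tau)^{-1/2}\,e^{-\frac{\pi i}{12}(\tau+\frac1\tau)}\,(\tilde p;\tilde p)_\infty \;,\\
\theta_0(u;\tau) &=e^{-\pi i\left(\frac{u^2}\tau-u+\frac\tau6+\frac1{6\tau}\right)}\;
2\sin\frac{\pi u}\tau\,\prod_\pm\bigl(\tilde p\,\e(\pm u/\tau);\tilde p\bigr)_\infty \;.
\end{aligned}
\ee
By symmetry we may assume $\im(\sigma/\tau)>0$. Then, by \cite{FV},
\be
\Gamma(u;\tau,\sigma)=e^{-\pi i\cQ(u)}\,
\frac{\Gamma\bigl(\frac u\tau;-\frac1\tau,\frac\sigma\tau\bigr)}
{\Gamma\bigl(\frac{u-\tau}\sigma;-\frac\tau\sigma,-\frac1\sigma\bigr)} \;,\qquad
\cQ(u)=\frac{(u-u_0)^3}{3\tau\sigma}-\frac{\tau^2+\sigma^2+1}{12\tau\sigma}\,(u-u_0) \;,
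\ee
with $u_0=\frac12(\tau+\sigma-1)$. Expanding both functions on the right with (\ref{def Gamma})
gives
\be
\label{modular series}
\Gamma(u)=e^{-\pi i\cQ(u)}\exp\Biggl[\,\sum_{m\geq1}
\frac{\e(mu/\tau)-(\tilde p\tilde q)^m\,\e(-mu/\tau)}{m(1-\tilde p^{\,m})(1-\tilde q^{\,m})}
+(\tau\leftrightarrow\sigma)\Biggr] \;.
\ee
For small $t$ and $\delta_0$, this is valid within a distance $\delta_0$ of each $\Delta_a$.

\paragraph{Derivation of (\ref{short}).} The constraint $\sum_a\Delta_a=2u_0$ implies
\be
\sum_{a,\pm}\cQ(\Delta_a\pm u)=2\Theta+2\cQ(0)-\frac{\tau+\sigma-1}{\tau\sigma}\,u^2 \;,
\ee
and a direct computation gives
\be
2\cQ(0)+\frac16\Bigl(\tau+\frac1\tau+\sigma+\frac1\sigma\Bigr)=\frac\beta6+\frac12 \;.
\ee
With (\ref{shift}) and (\ref{modular theta}), the elementary factors of the pair interaction
combine into
\be
-\,e^{-\pi i\left(2\Theta+\frac{u^2}{\tau\sigma}+\frac\beta6+\frac12\right)}\;
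4\sin\frac{\pi u}\tau\,\sin\frac{\pi u}\sigma \;.
\ee
In the logarithm of the remaining factors, the coefficient of $\frac2m\cos(2\pi mu/\tau)$ is
\be
\frac{\sum_a\bigl[\tilde y_a^m-(\tilde p\tilde q/\tilde y_a)^m\bigr]}
{(1-\tilde p^{\,m})(1-\tilde q^{\,m})}-\frac{\tilde p^{\,m}}{1-\tilde p^{\,m}}=a_m \;,
\ee
where we used $\tilde y_1\tilde y_2\tilde y_3=\tilde p\tilde q$. This proves the formula for $F$.
The one for $\kappa$ follows from the same identities at $u=0$, together with
$(-i\tau)^{-1/2}(-i\sigma)^{-1/2}e^{-\pi i/4}=\omega$.

\section{The long-distance bound}
\label{app: long}

\paragraph{The gamma functions.} Let $\varrho=\im(\tau+\sigma)$ and consider first the strip
$\frac14\varrho\leq\im u\leq\frac34\varrho$. There, $t^2$ times the $m$-th term of the series
(\ref{def Gamma}) is at most $Ct^2e^{-cmt}/\bigl(m\min(1,mt)^2\bigr)\leq C/m^3$. By dominated
convergence, uniformly in the strip,
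\be
t^2\log\Gamma(u)=-\frac{i}{2\pi^2\hat\tau\hat\sigma}\sum_{m\geq1}\frac{\sin(2\pi m\re u)}{m^3}+o(1)
=-\frac{\pi i}{3\hat\tau\hat\sigma}\,B_3\bigl(\{\re u\}\bigr)+o(1) \;.
\ee
Here $B_3(x)=x(x-\frac12)(x-1)$ and $\{x\}$ is the fractional part.

Assume, by symmetry, that $\im\tau\leq\im\sigma$. Any point with $\im u=\cO(t)$ is moved into the
strip by a bounded number of shifts by $\tau$. Each shift multiplies or divides $\Gamma$ by a
function $\theta_0(v;\sigma)$ with $\im v=\cO(t)$. In its product formula, all but a bounded
number of factors contribute $\cO(1/t)$ in total to $\log|\theta_0|$, because
$-\sum_{m\geq1}\log(1-e^{-cmt})=\cO(1/t)$. Each remaining factor is comparable with the distance
from $v$ to its nearest zero. When we divide, those zeros either correspond to poles of $\Gamma$
or lie at distance at least $\varrho/4$. Thus, once nearby poles are removed as in (\ref{long}),
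the shifts increase $\log|\Gamma|$ by at most $\cO(1/t)$. For the same reason
$|\Gamma(u)\Gamma(-u)|^{-1}\leq e^{C/t}$.

Since $t^2\re(2\pi i\Theta)=-2\gamma x_1x_2x_3+o(1)$, we obtain the first inequality in
(\ref{long}) with
\be
V(u)=2x_1x_2x_3-\frac13\sum_{a,\pm}B_3\bigl(\{x_a\pm u\}\bigr) \;.
\ee
This is the potential of the Cardy-like limit \cite{Honda,Ardehali}.

\paragraph{The potential.} The function $V$ is even, periodic and continuously differentiable.
It vanishes at $u=0$ because $\sum_aB_3(x_a)=3x_1x_2x_3$. Let $x_3$ be the largest of the $x_a$.
For $0\leq u\leq\frac12$,
\be
\frac12\,\frac{dV}{du}=\sum_a\min(u,x_a)-2u+\max(u-1+x_3,\,0) \;.
\ee
If $x_3\leq\frac12$ this is non-negative because $\min(u,x_a)\geq2ux_a$. If $x_3>\frac12$ it is
non-negative because $\min(u,x_3)=u$ and $\min(u,x_1)+\min(u,x_2)\geq\min(u,1-x_3)$. So $V$ is
non-decreasing on $[0,\frac12]$, and it equals $u^2$ for $u\leq\min_ax_a$. This is the second
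inequality in (\ref{long}).

\section{A constant term identity}
\label{app: CT}

Both sides of (\ref{wick}) are Laurent polynomials in $\tilde q$, so we may take $0<\tilde q<1$.
In terms of the functional (\ref{functional}), the Macdonald identity for the affine root system
$A_{N-1}$ \cite{Mac72} reads
\be
\sum_\lambda\langle\chi_\lambda\rangle\,D_{\lambda+\rho}(X)
=D_\rho(X)\,(\tilde q;\tilde q)_\infty^{N-1}\prod_{i\neq j}(\tilde qX_i/X_j;\tilde q)_\infty \;.
\ee
By the orthogonality of characters, it implies
\be
\langle g\rangle=\frac{(\tilde q;\tilde q)_\infty^{N-1}}{N!}\oint\prod_i\frac{dX_i}{2\pi iX_i}\;
g(X)\prod_{i\neq j}(X_i/X_j;\tilde q)_\infty \;.
\ee
This is the orthogonality measure of the Macdonald polynomials $P_\lambda$ with parameters
$(\tilde q,0)$. For partitions $\lambda,\lambda'$ with at most $N$ parts one has
\cite[Ch.~VI, (9.5) and \S9, Example~1]{MacBook}
\be
\bigl\langle P_\lambda(X)\,P_{\lambda'}(X^{-1})\bigr\rangle
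=\delta_{\lambda\lambda'}\prod_{i=1}^{N-1}(\tilde q;\tilde q)_{\lambda_i-\lambda_{i+1}} \;.
\ee
The $P_\lambda$ are also orthogonal for the scalar product on symmetric functions defined by
\be
(T_\alpha,T_{\alpha'})=\delta_{\alpha\alpha'}\,z_\alpha\prod_i(1-\tilde q^{\,\alpha_i}) \;,
\ee
with $(P_\lambda,P_\lambda)=\prod_{i\geq1}(\tilde q;\tilde q)_{\lambda_i-\lambda_{i+1}}$
\cite[Ch.~VI, (4.7) and (6.19)]{MacBook}. In degree less than $N$ every partition has
$\lambda_N=0$, so the two norms agree. The two scalar products then coincide, which is
(\ref{wick}).

\end{document}
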